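\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\Kos}{\mathsf{Kos}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\G}{\Gamma}
\newcommand{\vf}{\varphi}
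\newcommand{\tH}{\widetilde{H}}

\title{The homology of the complex of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The planar graphs on $n$ labeled vertices form a simplicial complex. We determine its Betti numbers, for all $n$ and in all degrees, over every field of characteristic different from $2$. The main step identifies the homology of the complex of $2$-connected planar graphs with one half of the cohomology of the moduli space $\cM_{0,n}$. As applications, we show that the complex of planar graphs has no odd torsion, that it has $2$-torsion for every even $n\ge 6$, and that the only classes in Kontsevich's even graph homology with planar representatives are the combinations of odd wheels.
\end{abstract}

\tableofcontents

\section{Introduction}

A family of graphs on the vertex set $\{1,\dots,n\}$ which is closed under deletion of edges is a simplicial complex. Interest in such complexes comes from the evasiveness conjecture \cite{KSS} and from knot invariants \cite{BBLSW}, \cite{Vas}. Their homology is known for disconnected graphs \cite{Vas}, for graphs which are not $2$-connected \cite{BBLSW}, \cite{Tur}, for graphs which are not $3$-connected \cite{Jon3}, for graphs with bounded matching size \cite{LSW}, and for many other families treated in the monograph \cite{Jon}.

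This paper is about the complex $\Pl_n$ of \emph{planar} graphs. Planarity has long been known to be evasive \cite{BEL}, and Jonsson's theory of pseudo-independence complexes \cite{Jon} shows that $\Pl_n$ has no reduced homology below degree $n-2$. To our knowledge, the homology of $\Pl_n$ has not been determined, even rationally.

To state the answer, consider the power series
\begin{equation}\label{uv}
u(z)=\sum_{k\ge1}t^{4k+1}\sum_{\substack{q\ge 2k+2\\ q\text{ even}}}\frac{z^q}{q!}\,,\qquad
v(z)=\sum_{k\ge1}t^{4k+1}\sum_{\substack{q\ge 2k+2\\ q\text{ odd}}}\frac{z^q}{q!}\,,
\end{equation}
and let $\la\in x\,\mathbb{Q}[t][[x]]$ be the unique solution of
\begin{equation}\label{lambda}
\la=-\log\big(1-x\,e^{u(\la)+v(\la)}\big).
\end{equation}
We prove (see Theorem \ref{thm:main}) that, over any field $\bbK$ of characteristic $\ne2$,
\begin{equation}\label{main}
\sum_{n\ge1}\ \sum_{w\in\mathbb{Z}}\ \dim \tH_{n-2+w}(\Pl_n;\bbK)\ t^w\,\frac{x^{n-1}}{(n-1)!}\ =\ \exp\big(e^{\la}\,u(\la)\big).
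\end{equation}
For $5\le n\le10$, the non-zero Betti numbers are as follows:
\[
\begin{array}{c|rrrrrr}
n&5&6&7&8&9&10\\ \hline
\tH_{n+3}&1&15&176&1988&22996&278820\\
\tH_{n+7}& & &1&28&547&9495\\
\tH_{n+8}& & & & &315&16884\\
\tH_{n+11}& & & & &1&45
\end{array}
\]
Formula \eqref{main} has the following consequences.

\begin{cor}\label{cor:torsion}
Let $n\ge5$.
\begin{itemize}
\item[(a)] The lowest non-zero group $\tH_i(\Pl_n;\mathbb{Q})$ lies in degree $i=n+3$. Its dimension is the number of permutations in $\bbS_n$ whose number of cycles is odd and at least $5$.
\item[(b)] The integral homology of $\Pl_n$ has no odd torsion.
\item[(c)] If $n$ is even, then $\tH_{3n-8}(\Pl_n;\mathbb{Z})$ has $2$-torsion. In particular, $\Pl_n$ is not homotopy equivalent to a wedge of spheres.
\end{itemize}
\end{cor}

We do not determine the whole $2$-primary part of the homology. Combining a step of our proof with Willwacher's theorem on triconnected graphs \cite{W3}, we also obtain

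\begin{cor}\label{cor:wheels}
In characteristic zero, a homology class of Kontsevich's even graph complex can be represented by a linear combination of planar graphs if and only if it is a linear combination of the classes of the odd wheels $W_3,W_5,W_7,\dots$.
\end{cor}

Our method comes from the computation of the cohomology of the full directed graph complex by Dolgushev and Rogers \cite{DR}. They use two filtrations. In the first, a graph is viewed as a \emph{frame} with decorations, and the decorations of a fixed frame form a complex with at most one-dimensional cohomology. In the second, which follows \cite{CGV}, a graph is taken apart at its cut vertices. Here the frames are planar graphs and the decorations are drawings on the sphere with additional loops and parallel edges. This connects planar graphs with $\cM_{0,n}$. The graphs with cut vertices form an acyclic complex in \cite{DR}. In our setting they do not, and they account for the non-linear form of \eqref{main}.

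Several other ingredients are borrowed. Switching an edge on and off at a separating set of vertices is a basic device of \cite{BBLSW} and \cite{Jon3}, and Tutte's decomposition is applied to Kontsevich's complex in \cite{W3}. The residue maps that we use belong to Getzler's gravity operad \cite{Get}. Claim \ref{cl:PI} is a homological form of a theorem of Jonsson \cite{Jon}. Decompositions by connectivity are also the standard tool for counting planar graphs \cite{GN}.

\subsection{Organization of the paper}

Section \ref{sec:complexes} introduces the complexes of planar graphs, of $2$-connected planar graphs and of planar maps. In Section \ref{sec:main}, we state the two theorems of the paper, derive Corollary \ref{cor:torsion}, and reduce the main theorem to three propositions. The $2$-connected case is treated in Section \ref{sec:B}, and the three propositions are proved in Section \ref{sec:cut}. Appendix \ref{app:aux} computes the homology of two auxiliary complexes. Appendix \ref{app:wheels} contains the proof of Corollary \ref{cor:wheels}.

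\subsection{Notational conventions}

The ground field $\bbK$ has characteristic $\neq2$. Graphs are simple unless stated otherwise. For a finite set $V$, we denote by $\Lambda(V)$ the exterior algebra on generators $e_{ab}=e_{ba}$ ($a\ne b\in V$) of degree $1$, with the derivation $\pa e_{ab}=1$. Monomials are identified, up to sign, with graphs on $V$. So the degree is the number of edges.

All complexes are finite-dimensional. We ``filter by'' a quantity when the differential changes it in only one direction. The associated graded differential consists of the terms which preserve this quantity.

For a non-empty finite set $\beta$, let $\cA(\beta)$ be the span of the spanning trees in $\Lambda(\beta)$ modulo the Arnold relations
\begin{equation}\label{arnold}
\pa(e_{ab}e_{bc}e_{ca})\,F=0\qquad(e_{ab}e_{bc}F\text{ a spanning tree}).
\end{equation}
We use two classical facts.
\begin{itemize}
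\item[(A1)] Fix a total order on $\beta$ and root all trees at the largest element. The trees in which every non-root vertex is smaller than its parent form a basis of $\cA(\beta)$ \cite{Arn}. We call them \emph{decreasing}. There are $(|\beta|-1)!$ of them.
\item[(A2)] The quotient of $\Lambda(\beta)$ by the disconnected graphs has homology only in degree $|\beta|-1$, of dimension $(|\beta|-1)!$ \cite{Vas}, \cite[Proposition 2.1]{BBLSW}. This homology is a quotient of $\cA(\beta)$, so it equals $\cA(\beta)$.
\end{itemize}

\section{The graph complexes $\sP$, $\sB$ and $\sK$}\label{sec:complexes}

Let $\sP(V)\subset\Lambda(V)$ be the subcomplex spanned by planar graphs. If $|V|=n$, then $H_E(\sP(V))=\tH_{E-1}(\Pl_n;\bbK)$.

\subsection{Blocks}

We regard a single edge on two vertices as $2$-connected. For $|S|\ge2$, let $\sB(S)$ be the span of the $2$-connected planar graphs with vertex set $S$. Its differential is $\pa$, with the terms which are not $2$-connected discarded. The \emph{excess} of such a graph with $E$ edges is $h=E-2|S|+3$, and we set
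\[
\cH_h(S):=H_{2|S|-3+h}\big(\sB(S)\big).
\]

A \emph{block forest} on $V$ is a family $\mathfrak{F}$ of subsets of $V$, each with at least two elements, whose incidence graph with $V$ is a forest. A graph is planar if and only if its blocks are. Hence, as graded vector spaces,
\begin{equation}\label{blocks}
\sP(V)=\bigoplus_{\mathfrak{F}}\ \bigotimes_{S\in\mathfrak{F}}\sB(S).
\end{equation}

For $|S|\ge3$ and distinct $i,j\in S$, define $\rho_{ij}:\sB(S)\to\sB(S-i)$ by
\[
\rho_{ij}(e_{ij'}e_{ij}\,G)=G
\]
whenever $G$ is a $2$-connected graph on $S-i$, and by zero on all other graphs. The terms of $\pa z$, $z\in\sB(S)$, with the two blocks $S-i$ and $\{i,j\}$ add up to $e_{ij}\rho_{ij}(z)$. So $\pa^2=0$ implies that $\rho_{ij}$ is a chain map. It preserves the excess. For $|S|=3$ it is an isomorphism between one-dimensional complexes.

\subsection{The moduli spaces $\cM_S$}

For $|S|\ge3$, let $\cM_S\cong\cM_{0,|S|}$ be the moduli space of configurations of distinct points on $\mathbb{CP}^1$ labeled by $S$. If $|S|\ge4$, then $\cM_S$ is the complement of the marked sections in the universal curve over $\cM_{S-i}$. The residue
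\[
\Res_{ij}:H^a(\cM_S)\to H^{a-1}(\cM_{S-i})
\]
is the restriction to the boundary of a tubular neighborhood of the $j$-th section, followed by integration along the circle.

Put a point $o\in S$ at infinity and let $m\notin S$. The forgetful map $\cM_{S\cup m}\to\cM_S$ is a fibration whose fiber is $\mathbb{C}$ with $|S|-1$ punctures. Fix distinct $c,d\in S-o$. The integral classes $\frac{1}{2\pi\sqrt{-1}}\,d\log\frac{z_m-z_j}{z_c-z_d}$, $j\in S-o$, restrict to a basis of $H^1$ of the fiber. So the Leray--Hirsch theorem gives the exact sequence
\begin{equation}\label{LH}
0\longrightarrow H^a(\cM_S)\longrightarrow H^a(\cM_{S\cup m})\xrightarrow{\ (\Res_{mj})_j\ }\bigoplus_{j\in S-o}H^{a-1}(\cM_S)\longrightarrow0.
\end{equation}
The first map is the pull-back. It commutes, up to sign, with $\Res_{ij}$ for $i,j\in S$. By induction, $H^\bullet(\cM_S)$ has the Poincar\'e polynomial $\prod_{j=2}^{|S|-2}(1+jq)$ and is generated by logarithmic classes of degree one. In particular, complex conjugation acts on $H^a(\cM_S)$ by $(-1)^a$.

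\subsection{Planar maps}

Let $|S|\ge3$. A \emph{map} on $S$ is a connected graph with vertex set $S$, possibly with loops and parallel edges, which is drawn on the oriented sphere so that every face has degree $\ge3$. Maps are taken up to orientation-preserving homeomorphisms which fix the vertices. They have no non-trivial automorphisms, since $|S|\ge 3$.

Let $\sK(S)$ be the span of maps with ordered edges, where reordering acts by the sign. The differential $\pa$ is the signed sum of the deletions of edges which are not bridges. Passing to the mirror image defines an involution $\sigma$ of $\sK(S)$.

The dual of a map is a ribbon graph of genus zero with all valencies $\ge3$ and with boundary circles labeled by $S$. Let $X(S)$ be the space of such ribbon graphs with positive edge lengths. We use the following theorem of Strebel, Harer, Mumford and Penner (see \cite{Har} and \cite[Theorem 2.1]{Kon}). \emph{Gluing a disc with a marked center to every boundary circle, and recording the perimeters, defines a homeomorphism $X(S)\cong\cM_S\times\mathbb{R}_{>0}^S$.} It is compatible with relabelings, and it takes $\sigma$ to complex conjugation.

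The complex $\sK(S)$ is the cellular Borel--Moore chain complex of $X(S)$. So, by Poincar\'e duality,
\begin{equation}\label{HK}
H_{2|S|-3+h}(\sK(S))\cong H^{|S|-3-h}(\cM_S)\otimes\sgn .
\end{equation}
Conjugation multiplies the orientation of $\cM_S$ by $(-1)^{|S|-3}$. Therefore $\sigma$ acts on \eqref{HK} by $(-1)^h$.

\section{The main theorem and the outline of the proof}\label{sec:main}

\begin{thm}\label{thm:main}
Identity \eqref{main} holds for every field $\bbK$ of characteristic $\neq 2$.
\end{thm}

Its proof rests on the following description of the $2$-connected case.

\begin{thm}\label{thm:B}
For $|S|\ge3$, there are isomorphisms, equivariant for the permutations of $S$,
\[
\cH_h(S)\cong\begin{cases}H^{|S|-3-h}(\cM_S)\otimes\sgn&\text{if $h$ is even},\\ 0&\text{if $h$ is odd}.\end{cases}
\]
For $|S|\ge4$, they take $\rho_{ij}$ to $\pm\Res_{ij}$.
\end{thm}

In particular, $\cH_h(S)=0$ for $h<0$, and a class of excess $h>0$ requires $|S|\ge h+3$.

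\begin{remark}
We have $\dim\cH_0(S)=(|S|-2)!$. This is the total Betti number of the complex of \emph{all} $2$-connected graphs \cite{BBLSW}, \cite{Tur}. So planarity is responsible for the classes of positive excess.
\end{remark}

\subsection{The proof of Theorem \ref{thm:main}}\label{sec:outline}

Replacing each factor of \eqref{blocks} by its homology, we get the graded vector space
\[
\cE(V):=\bigoplus_{\mathfrak{F}}\ \bigotimes_{S\in\mathfrak{F}}H_\bullet(\sB(S)).
\]

\begin{defi}
In a tensor product of homogeneous classes, a block is \emph{light} if its class has excess $0$, and \emph{heavy} otherwise. The \emph{weight} $w$ of the product is the sum of $2h+1$ over the heavy blocks, where $h$ is the excess. A weight-graded complex associated with a vertex set $V$ is \emph{diagonal} if its part of weight $w$ has homology only in degree $|V|-1+w$.
\end{defi}

The terms of $\pa$ which break a block $S$ into two blocks $S_1,S_2$ induce maps $H_\bullet(\sB(S))\to H_\bullet(\sB(S_1))\otimes H_\bullet(\sB(S_2))$. Let $D_0$ be the operator on $\cE(V)$ which deletes a block of size two, or applies one of these maps to a block, keeping only the terms in which at least one of $S_1,S_2$ is light.

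\begin{prop}\label{prop:model}
There is a differential $D$ on $\cE(V)$ whose homology is isomorphic to $H_\bullet(\sP(V))$, such that $D_0$ preserves the weight and $D-D_0$ raises it.
\end{prop}

Thus $D_0^2=0$. Let $\cC(V)$ be the quotient of $(\cE(V),D_0)$ by the disconnected block forests. Put $y(z)=u(z)+v(z)$.

\begin{prop}\label{prop:conn}
The complex $\cC(V)$ is diagonal. Let $\gamma=\sum_{n\ge1}\gamma_n(t)x^n/n!$, where the coefficient of $t^w$ in $\gamma_n$ is the dimension of the weight $w$ homology of $\cC(\{1,\dots,n\})$. Then $d\gamma/dx=e^{\la+y(\la)}$.
\end{prop}

\begin{prop}\label{prop:lower}
The weight $w$ part of $(\cE(V),D_0)$ has no homology in degrees below $|V|-1+w$.
\end{prop}

We now deduce Theorem \ref{thm:main}. Filter $(\cE(V),D_0)$ by the number $c$ of connected components. The graded pieces are sums of tensor products of complexes $\cC$. By Proposition \ref{prop:conn}, their weight $w$ homology lies in degree $|V|-c+w$. Together with Proposition \ref{prop:lower}, this shows that $(\cE(V),D_0)$ is diagonal. Taking Euler characteristics weight by weight, we see that its homology has the generating series
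\[
\sum_{c\ge1}(-1)^{c-1}\frac{\gamma^c}{c!}=1-e^{-\gamma}.
\]

Next, filter $(\cE(V),D)$ by weight. The higher differentials of the spectral sequence raise the weight and lower the degree, so they vanish on diagonal homology. Hence the left-hand side of \eqref{main} is
\[
\frac{d}{dx}\big(1-e^{-\gamma}\big)=e^{\la+y(\la)-\gamma}.
\]

It remains to find $\gamma$. By \eqref{lambda}, $x=(1-e^{-\la})e^{-y(\la)}$. Since $v'=u$, we get
\[
\frac{d\gamma}{d\la}=e^{\la+y}\,\frac{dx}{d\la}=1-(e^\la-1)(u+u')=\frac{d}{d\la}\Big(\la+v-(e^\la-1)u\Big).
\]
So $\gamma=\la+v-(e^\la-1)u$, and $\la+y-\gamma=e^\la u$. This proves \eqref{main}. \qed

\subsection{The proof of Corollary \ref{cor:torsion}}

Let $L=-\log(1-x)$. The lowest positive power of $t$ in \eqref{main} is $t^5$, and its coefficient is $\frac{d}{dx}\sum L^q/q!$, summed over odd $q\ge5$. Since $L^q/q!$ counts permutations with $q$ cycles, this proves (a). The Betti numbers over $\mathbb{Q}$ and over $\mathbb{F}_p$ agree for odd $p$, which proves (b).

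For (c), note that $r$ heavy blocks $S_1,\dots,S_r$ satisfy $\sum(|S_a|-1)\le n-1$ and $|S_a|\ge h_a+3$. So $w\le2(n-1)-3r$. The top degree $3n-7$ of $\Pl_n$ corresponds to $w=2n-5$. This forces $r=1$ and $h_1=n-3$, which is impossible for even $n$. Hence $\tH_{3n-7}(\Pl_n;\mathbb{Z})=0$. By the universal coefficient theorem, it suffices to show that the sum of all maximal planar graphs is a cycle modulo $2$.

Let $G$ be a planar graph with $3n-7$ edges. It is a maximal planar graph minus an edge, so it is $2$-connected. We count the edges which can be added to $G$. If $G$ is $3$-connected, its embedding is unique and has exactly one non-triangular face, a quadrilateral. Neither diagonal of this face is an edge of $G$, since its ends would separate $G$. So the count is $2$.

Otherwise, let $G-\{a,b\}$ have $s\ge2$ components. Each component, together with $a$, $b$ and the edge $ab$, spans a planar graph. Euler's inequality for these graphs gives $3n-7\le3n-5-s$. Hence $s=2$, and $G$ consists of two maximal planar graphs $G_1,G_2$ glued along $ab$. An edge $c_1c_2$ can be added exactly when each $c_p$ is the third vertex of a face of $G_p$ containing $ab$. There are two choices for $c_p$ unless $G_p$ is a triangle. As $n\ge5$, the count is even. \qed

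\section{Analyzing the complex $\sB(S)$}\label{sec:B}

In this section we prove Theorem \ref{thm:B}. Let $|S|\ge3$. For a connected graph $\G$ on $S$ drawn on the sphere, possibly with loops and parallel edges, let $\vf(\G)\in\sB(S)$ be the underlying graph if it is simple and $2$-connected, and $0$ otherwise.

\begin{claim}\label{cl:chain}
If $\G$ has no face of degree $1$, then $\vf(\pa\G)=\pa\vf(\G)$. In particular, $\vf:\sK(S)\to\sB(S)$ is a chain map.
\end{claim}
\begin{proof}
This is clear if $\G$ is simple. Suppose that $\G$ has a loop. Both sides of the loop contain vertices, since otherwise an innermost loop would bound a face of degree $1$. So the base of the loop is a cut vertex of $\G$ and of all terms of $\pa\G$, and both sides of the identity vanish. If $\G$ has parallel edges and no loops, then $\pa\G$ has simple terms only when $\G$ has exactly one pair of parallel edges. The images of these two terms cancel.
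\end{proof}

By \eqref{HK}, the first part of Theorem \ref{thm:B} follows from

\begin{prop}\label{prop:qiso}
The restriction of $\vf$ to the invariants $\sK(S)^\sigma$ is a quasi-isomorphism.
\end{prop}

\subsection{Frames}

The \emph{frame} of a map is the simple graph obtained by erasing the loops, merging parallel edges and forgetting the drawing. Let $\sK'\subset\sK(S)$ be the subcomplex spanned by the maps whose frames have a cut vertex. As we just saw, it contains all maps with loops. Also, $\vf(\sK')=0$.

\begin{claim}\label{cl:loops}
The complex $\sK'$ is acyclic.
\end{claim}
\begin{proof}
Filter by the number of edges which are not loops. The associated graded complex is a direct sum over loopless maps $\G_0$ with a cut vertex. Call a diagonal of a face of $\G_0$ \emph{closed} if it joins two corners at the same vertex. The summand of $\G_0$ is the augmented chain complex of the simplicial complex of non-crossing sets of closed diagonals.

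Since $\G_0$ has a cut vertex, the boundary of some face visits some vertex $a$ more than once. Take the closed diagonal which joins two consecutive visits. No closed diagonal at $a$ crosses it. No closed diagonal at another vertex crosses it either, because two closed curves on the sphere cannot cross exactly once. So the simplicial complex is a cone.
\end{proof}

Call a pair of vertices $\{a,b\}$ of a graph $G$ \emph{thick} if $a$ and $b$ are joined by three internally disjoint paths of length $\ge2$. Let $T(G)$ be the set of thick pairs, and let $T'(G)\subset T(G)$ consist of those for which $G-\{a,b\}$ is disconnected.

\begin{claim}\label{cl:toggle}
Let $ab$ be a non-edge of $G$. Suppose that one of the graphs $G$, $G+ab$ is $2$-connected and has $\{a,b\}$ in its set $T'$. Then both are $2$-connected, and they have the same sets $T$ and $T'$. In every drawing of $G$ on the sphere, possibly with parallel edges, $a$ and $b$ lie on a common face.
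\end{claim}
\begin{proof}
The vertices $a$ and $b$ are joined by three internally disjoint paths in $G$. Hence $G$ and $G+ab$ have the same separating sets of size $\le2$. In particular, both are $2$-connected, and every component of $G-\{a,b\}$ is adjacent to both $a$ and $b$.

Let $\{c,d\}\neq\{a,b\}$ be thick in $G+ab$, with one of the three paths using $ab$. We may assume that $c$ lies in a component $C_1$ of $G-\{a,b\}$. Then $d\in C_1\cup\{a,b\}$, as two vertices cannot separate $c$ from $d$. Let $C_2$ be another component. A path from $c$ to $d$ which visits $C_2$ contains both $a$ and $b$ and does not use $ab$. At most one of our three paths contains both $a$ and $b$. So none of them visits $C_2$, and we may replace $ab$ by a path through $C_2$. Thus $T(G)=T(G+ab)$, and then $T'(G)=T'(G+ab)$.

Finally, some corner at $a$ lies between edges leading to different components of $G-\{a,b\}$. The cycle which bounds the corresponding face must pass through $b$.
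\end{proof}

\begin{claim}\label{cl:dichotomy}
A $2$-connected graph $G$ on $S$ has $T'(G)=\emptyset$ if and only if it is $3$-connected or outerplanar.
\end{claim}
\begin{proof}
A $3$-connected graph has no separating pair. An outerplanar graph has no thick pair, since it contains no subdivision of $K_{2,3}$.

Conversely, let $T'(G)=\emptyset$ and let $G$ not be $3$-connected. By Tutte's theorem \cite{Tut}, $G$ is obtained by gluing $3$-connected graphs, cycles and bonds along virtual edges, in a tree-like way, with no two cycles and no two bonds adjacent. A $3$-connected piece would have a virtual edge, and the ends of this edge would form a pair in $T'(G)$. The same is true for a bond with three or more virtual edges. So $G$ consists of cycles glued along edges in a tree-like way, with at most two cycles at each edge. Such a graph is outerplanar.
\end{proof}

\subsection{The proof of Proposition \ref{prop:qiso}}

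Taking $\sigma$-invariants is exact. So, by Claim \ref{cl:loops}, we may replace $\sK(S)$ by $\sK(S)/\sK'$. Deleting an edge can only shrink $T(G)$, and if $T(G)$ is unchanged, it can only enlarge $T'(G)$. We filter $\sB(S)$ first by $|T|$ and then by $|T'|$. We filter $\sK(S)/\sK'$ in the same way, using the frames. The map $\vf$ respects these filtrations, and the associated graded complexes split according to the pair of sets $(T,T')$.

\medskip\noindent
{\bf Case 1: $T'\neq\emptyset$.} Fix $\{a,b\}\in T'$. By Claim \ref{cl:toggle}, multiplication by $e_{ab}$ is a contracting homotopy for the piece of $\sB(S)$. Filter the piece of $\sK(S)/\sK'$ by the number of edges which do not join $a$ to $b$. The result is a direct sum over maps $\G_0$ with no edge $ab$. The faces of $\G_0$ are bounded by cycles. So a map in the summand of $\G_0$ is obtained by choosing any subset of the faces which contain both $a$ and $b$, and drawing one edge $ab$ in each. There is at least one such face. Hence the summand is the augmented chain complex of a simplex, and both pieces are acyclic.

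\medskip\noindent
{\bf Case 2: $T'=\emptyset$.} Filter further by the number of edges of the frame. It then suffices to treat the map $\sK_G^\sigma\to\bbK G$, where $\sK_G$ is spanned by the loopless maps with a fixed frame $G$. Note that the ends of two parallel edges of a map separate its frame, since there are no faces of degree $2$. By Claim \ref{cl:dichotomy}, there are two possibilities.

If $G$ is $3$-connected, then the maps in $\sK_G$ are simple. By Whitney's uniqueness theorem there are two of them, exchanged by $\sigma$. Their sum is sent to $2G$.

If $G$ is outerplanar, it consists of a unique Hamiltonian cycle and $s\ge0$ non-crossing chords. The edges of the cycle cannot be doubled. Each chord is drawn on one side of the cycle, on the other side, or on both. So $\sK_G$ is the cellular chain complex of the cube $[0,1]^s$, up to a shift, and $\vf$ is the augmentation. Thus $\vf:\sK_G\to\bbK G$ is a quasi-isomorphism. As $\vf\sigma=\vf$, the same holds for its restriction to $\sK_G^\sigma$. \qed

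\subsection{The end of the proof of Theorem \ref{thm:B}}

Let $|S|\ge4$. We say that a map has a \emph{fold} if $i$ is univalent, its edge $e$ goes to $j$, and $e$ together with a loop $\ell$ at $j$ bounds a face of degree $3$. Define $r:\sK(S)\to\sK(S-i)$ by
\[
r(e\,\ell\,\G'')=\G''
\]
for maps with a fold. Here the right-hand side is read as $0$ if $\G''$ has a face of degree $2$. On all other maps, $r=0$. Clearly $r$ commutes with $\sigma$. The second part of Theorem \ref{thm:B} follows from the next two claims.

\begin{claim}
The operator $r$ is a chain map, and \eqref{HK} takes it to $\pm\Res_{ij}$.
\end{claim}
\begin{proof}
Adding an edge to a map does not affect its triangular faces. So the cells of the maps with a fold form an open set $U\subset X(S)$. In dual terms, a point of $U$ is a point of $X(S-i)$ together with a stem, which is attached at some point of the $j$-th boundary circle and ends in a loop around $i$. Thus $U\cong Y\times\mathbb{R}_{>0}^2$, where $p:Y\to X(S-i)$ is the bundle of $j$-th boundary circles.

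Restrict a Borel--Moore chain to $U$, drop the factor $\mathbb{R}_{>0}^2$, and push forward along $p$. A cell with the stem attached at a vertex goes to the underlying cell. A cell with the stem attached inside an edge goes to zero. So this operation is $\pm r$. Under Poincar\'e duality, it becomes the pull-back along $\iota:Y\subset X(S)\to\cM_S$, followed by integration along the fibers of $p$.

The space $\cM_S$ is a classifying space of the pure mapping class group. So the homotopy class of $\iota$ depends only on the topological family of marked spheres over $Y$. This family is the pull-back of the family over $X(S-i)$, with one more marked point $i$. The point $i$ lies in the $j$-th disc, on the radius which ends at the chosen boundary point. Sliding $i$ along this radius towards $j$, we identify $\iota$, up to homotopy, with the inclusion of the boundary of a tubular neighborhood of the $j$-th section.
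\end{proof}

\begin{claim}
The chain maps $\rho_{ij}\vf$ and $\vf r$ are homotopic.
\end{claim}
\begin{proof}
Put $\theta(e\,\G')=\vf(\G')$ if $i$ is univalent and its edge $e$ goes to $j$, where $\G'$ is obtained by removing $i$. Put $\theta=0$ on all other maps. We check that
\[
\theta\pa+\pa\theta=\rho_{ij}\vf-\vf r .
\]

Let $\G=e\,\G'$ be as above. Then $\vf(\G)=0$, and the left-hand side gives $\pa\vf(\G')-\vf(\pa\G')$. If $\G$ has no fold, then $\G'$ has no face of degree $1$, and this difference vanishes by Claim \ref{cl:chain}. If $\G=e\,\ell\,\G''$ has a fold, the difference is $-\vf(\G'')=-\vf r(\G)$.

Next, let $i$ be bivalent, so that $r(\G)=0$. If the neighbors of $i$ are $j$ and $j'\ne j$, then $\theta\pa\G=\rho_{ij}\vf(\G)$ by the definitions. If both edges at $i$ go to $j$, the two terms of $\theta\pa\G$ cancel, and $\vf(\G)=0$.

In all remaining cases every term is zero. (A vertex with one loop and one other edge would create a face of degree $1$.)
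\end{proof}

Theorem \ref{thm:B} is proved. \qed

\section{On graphs with cut vertices}\label{sec:cut}

\subsection{The proof of Proposition \ref{prop:model}}

Using \eqref{blocks}, write $\pa=\pa_0+\delta$, where $\pa_0$ is the sum of the differentials of the factors. A term of $\delta$ deletes a bridge, or breaks one block into $q\ge2$ blocks. A bridge has excess $0$. In the second case, the sizes of the new blocks add up to $|S|+q-1$, so the total excess grows by $q-2$. In both cases, the number of blocks plus twice the number of components increases.

For every $S$, choose a contraction of $\sB(S)$ onto its homology, with inclusion $I$, projection $P$ and homotopy $\eta$. Note that $\eta$ raises the excess by $1$. Extend these to the tensor products in \eqref{blocks}, using the homotopy $\sum(IP)\otimes\dots\otimes(IP)\otimes\eta\otimes1\otimes\dots\otimes1$. The perturbation lemma \cite{Cra} provides the differential
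\[
D=\sum_{s\ge0}\pm P(\delta\eta)^s\delta I
\]
on $\cE(V)$. The sum is finite, and the homology of $D$ is that of $\sP(V)$.

Every term of $D$ is composed of operations on single blocks. So each block of the output descends from a unique block of the input, and the total excess of the descendants of a given block never decreases along the way. Hence every heavy block has a heavy descendant. The weight is twice the total excess plus the number of heavy blocks, so it cannot decrease. It is preserved exactly by the terms which involve no $\eta$, have $q=2$ or delete a bridge, and do not produce two heavy blocks from one. These terms form $D_0$. \qed

\subsection{Assembling a connected graph from a trunk and branches}

Let $V=W\sqcup\{o\}$, and call $o$ the \emph{root}. In $\cC(V)$, the differential cannot decrease the number of blocks which contain $o$. If there is exactly one such block, and this remains so, then its excess cannot increase.

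For even $h\ge0$ and $W\neq\emptyset$, let $\cD_h(W)$ be the resulting subquotient of $\cC(V)$. In it, $o$ lies in exactly one block, and this \emph{root block} has excess $h$. Let $\cL_h(W)\subset\cD_h(W)$ be the subcomplex in which all other blocks are light. We write $\cC_0$ for the weight zero part of $\cC$.

For a diagonal family of complexes indexed by the sets $W$, its \emph{series} is the sum of $t^wx^{|W|}/|W|!$ over a homogeneous basis of the homology, with one set $W$ of each size. The following claim is proved in Section \ref{sec:records}.

\begin{claim}\label{cl:L}
Assume that $\cC_0(\beta)$ is diagonal whenever $|\beta|\le|W|$. Then $\cL_h(W)$ is diagonal. With $L=-\log(1-x)$, its homology is counted by the series
\[
L\quad\text{for }h=0,\qquad\qquad t^{2h+1}\sum_{q\ge h+2}\frac{L^q}{q!}\quad\text{for }h>0.
\]
\end{claim}

\begin{proof}[Proof of Proposition \ref{prop:conn}]
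We show by induction on $|V|$ that $\cC(V)$ and all $\cD_h(W)$ are diagonal. The case $|V|=1$ is trivial.

The \emph{trunk} of a basis vector of $\cD_h(W)$ consists of the root block and all light blocks which can be reached from it through light blocks. Let $W_0$ be the set of its non-root vertices. The remaining blocks form \emph{branches}. Each branch is attached at a vertex $j\in W_0$ by a single heavy block, so it is a vector of some $\cD_{h'}(W')$ with root $j$ and $h'>0$.

Breaking a block of the trunk does not change $W_0$. Breaking a block of a branch enlarges $W_0$ if it produces a light block containing $j$. The other terms which act on the branch are exactly those of the differential of $\cD_{h'}(W')$. So we may filter by $|W_0|$, and the associated graded complex is a direct sum of complexes
\[
\cL_h(W_0)\otimes\bigotimes_{\text{branches}}\cD_{h'}(W').
\]
Their factors are diagonal, by Claim \ref{cl:L} and the inductive hypothesis. Sizes, weights and degrees are additive, so these products are diagonal as well. As the differential preserves the weight, the spectral sequence degenerates. Thus $\cD_h(W)$ is diagonal.

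Let $\la_*$ be the series of $\cD_0$, and let $y_*$ be the sum of the series of the $\cD_h$ with $h>0$. Each vertex of $W_0$ carries an arbitrary set of branches. So the series of $\cD_h$ is obtained from that of $\cL_h$ by the substitution $x\mapsto xe^{y_*}$. This gives
\[
\la_*=-\log(1-xe^{y_*}),\qquad y_*=\sum_{k\ge1}t^{4k+1}\sum_{q\ge2k+2}\frac{\la_*^q}{q!}=y(\la_*).
\]
Hence $\la_*=\la$.

Finally, filter $\cC(V)$ by the number of blocks at $o$, and then by the sum of their excesses. We get the direct sum, over the partitions of $W$, of the tensor products of the complexes $\bigoplus_h\cD_h$ of the parts. So $\cC(V)$ is diagonal, and its series, which is $d\gamma/dx$, equals $e^{\la+y(\la)}$.
\end{proof}

\subsection{The proof of Claim \ref{cl:L}}\label{sec:records}

In degree $|\beta|-1$, the complex $\cC_0(\beta)$ is spanned by trees. In degree $|\beta|$, one block is a triangle and the others are edges, and the differential gives the relations \eqref{arnold}. So, by our assumption, the homology of $\cC_0(\beta)$ is $\cA(\beta)$ for $|\beta|\le|W|$.

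Let $S\cup o$ be the root block, and filter $\cL_h(W)$ by $|S|$. In the associated graded complex, each $j\in S$ carries a factor $\cC_0(\beta_j)$, where $j\in\beta_j$ and the sets $\beta_j$ partition $W$. So the first page is
\begin{equation}\label{page}
\bigoplus_{S\subset W}\cH_h(S\cup o)\otimes\cA_S .
\end{equation}
Here $\cA_S$ is spanned by the forests on $W$ with exactly one vertex of $S$ in each tree, modulo Arnold relations. We regard the vertices in $S$ as the roots of the trees.

The summand of $S$ lies in degree $|W|+|S|-1+h$. So the only possible further differential lowers $|S|$ by one. It comes from breaking off a single edge from the root block, and it is given by
\begin{equation}\label{d1}
z\otimes F\ \longmapsto\ \sum_{i\ne j\in S}\pm\,\rho_{ij}(z)\otimes e_{ij}F .
\end{equation}

Fix a total order on $W$. A rooted forest is \emph{standard} if every vertex with a non-root parent is smaller than this parent. Applying (A1) with each root declared to be largest, we see that the standard forests form a basis of $\cA_S$. A vertex is a \emph{record} if it is larger than all its proper ancestors. In particular, roots are records.

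\begin{claim}\label{cl:straight}
Every forest $F$ is a linear combination of standard forests whose records are among the records of $F$.
\end{claim}
\begin{proof}
Let $c$ be a vertex with a non-root parent $b<c$, and let $a$ be the parent of $b$. Relation \eqref{arnold} gives
\begin{equation}\label{move}
F=\pm F_1\pm F_2 .
\end{equation}
In $F_1$, both $b$ and $c$ are children of $a$. In $F_2$, $c$ is a child of $a$ and $b$ is a child of $c$. All other parents are unchanged. In both forests, $c$ and its descendants in $F$ lose the ancestor $b$. Since $b<c$, this does not change which of them are records. In $F_2$, the vertex $b$ and its other descendants gain the ancestor $c$. So $F_1$ has the same records as $F$. The records of $F_2$ are among those of $F$, and $b$ is not one of them.

Always choose $c$ as large as possible. Then no vertex larger than $c$ descends from $b$. So these vertices keep their depths, while the depth of $c$ drops. Hence the process terminates.
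\end{proof}

Filter \eqref{page} by the number of records. Let $F$ be standard, with distinct roots $i$ and $j$, and consider $e_{ij}F$, in which $i$ becomes a child of $j$.
\begin{itemize}
\item If $i<j$, then $i$ ceases to be a record and no new records appear.
\item If $i>j$, the records are unchanged. The only vertices which violate standardness are the children $c>i$ of $i$, that is, the other records in the tree of $i$. Apply \eqref{move} with $a=j$ and $b=i$ to each of them. Modulo forests with fewer records, we get $\pm$ the standard forest in which all these vertices are children of $j$.
\end{itemize}

In a standard forest, the records are the roots and those of their children which are larger than the root. Erase the edges between records. What remains is a forest $\Phi$ of decreasing trees, whose set of roots $R$ is the set of records. The original forest is recovered from $\Phi$ and a partition $\pi$ of $R$, by joining the minimum of each part to the other elements of this part. Every pair $(\Phi,\pi)$ occurs, and $S$ is the set $\min\pi$ of these minima.

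Thus the associated graded complex is a direct sum over the forests $\Phi$. The summand of $\Phi$ is
\begin{equation}\label{kos}
\bigoplus_{\pi\text{ a partition of }R}\cH_h(\min\pi\cup o).
\end{equation}
Its differential merges two parts with minima $j<i$ by means of $\pm\rho_{ij}$.

We now apply Theorem \ref{thm:B} and Claim \ref{cl:kos} from Appendix \ref{app:aux}. For $h>0$, the complex \eqref{kos} is acyclic if $|R|<h+2$. Otherwise, its homology is one-dimensional and lies at $|S|=h+2$, which is degree $|W|+2h+1$. For $h=0$, it is acyclic unless $|R|=1$, in which case it is one-dimensional and lies in degree $|W|$. In both cases this is the diagonal degree, so the spectral sequence degenerates. Forests of $q$ decreasing trees are counted by $L^q/q!$, and Claim \ref{cl:L} follows. \qed

\subsection{The proof of Proposition \ref{prop:lower}}

Filter $(\cE(V),D_0)$ by the sum of the sizes of the heavy blocks. The associated graded differential acts only on light blocks. So we may fix the heavy blocks $S_1,\dots,S_r$ and their classes, of excesses $h_1,\dots,h_r$.

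Call a partition $\pi$ of $V$ \emph{admissible} if $S_1,\dots,S_r$ and the non-singleton parts of $\pi$ form a block forest. Refinements of admissible partitions are admissible. The light blocks form an arbitrary block forest whose partition into connected components is admissible. Filter their complex by the number of components. By Proposition \ref{prop:conn} in weight zero, its homology is the homology of
\begin{equation}\label{adm}
\Big(\bigoplus_{\pi\text{ admissible}}\ \bigotimes_{\beta\in\pi}\cA(\beta),\ \pa\Big).
\end{equation}

Let $\Sigma$ be the simplicial complex of \emph{all} graphs on $V$ whose partition into components is admissible. By (A2), the same filtration shows that \eqref{adm} also computes the homology of the span of $\Sigma$ in $\Lambda(V)$.

Consider the graphic matroid of the complete graph on $V$ with each $S_a$ contracted. Its rank is $\varrho=|V|-1-\sum_a(|S_a|-1)$. If $G\in\Sigma$ and an edge is not in the closure of $G$, then this edge joins different components of the union of $G$ and the heavy blocks. So adding it keeps $G$ in $\Sigma$. By Claim \ref{cl:PI}, the complex \eqref{adm} has no homology below degree $\varrho$.

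Adding the degrees of the heavy blocks and using $|S_a|\ge h_a+3$, we find no homology below degree
\[
\varrho+\sum_a(2|S_a|-3+h_a)=|V|-1+\sum_a(|S_a|-2+h_a)\ \ge\ |V|-1+w .
\]
This proves Proposition \ref{prop:lower}, and completes the proof of Theorem \ref{thm:main}. \qed

\appendix

\section{Homology of two auxiliary complexes}\label{app:aux}

For any integer $h$ and $|S|\ge2$, put $N_h(S)=H^{|S|-2-h}(\cM_{S\cup o})$. This space is zero for $h<0$. For a finite totally ordered set $R$, let
\[
\Kos_h(R)=\bigoplus_{\pi}N_h(\min\pi),
\]
where $\pi$ runs over the partitions of $R$ with at least two parts. We grade it by the number of parts. The differential merges two parts with minima $j<i$ by means of $\pm\Res_{ij}$, and is zero on partitions with two parts. We allow any choice of signs for which it squares to zero.

For even $h>0$, the complex \eqref{kos} is of this form. For $h=0$, it has one more summand $\bbK$, corresponding to the partition with one part.

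\begin{claim}\label{cl:kos}
Let $h\ge0$. The complex $\Kos_h(R)$ is acyclic if $|R|<h+2$. Otherwise its homology is one-dimensional and lies in degree $h+2$. For $h=0$, the complex \eqref{kos} is acyclic if $|R|\ge2$.
\end{claim}
\begin{proof}
We use induction on $|R|$, the case $|R|\le1$ being trivial. Let $m=\max R$ and $R'=R-m$. The partitions in which $m$ is not a singleton span a subcomplex $A$. They are indexed by pairs $(\pi',j)$, where $\pi'$ is a partition of $R'$ with at least two parts and $j\in\min\pi'$. The quotient $Q$ has one summand $N_h(\min\pi'\cup m)$ for every partition $\pi'$ of $R'$.

The component $Q\to A$ of the differential preserves $\pi'$. If $\pi'$ has at least two parts, then by \eqref{LH} this component is surjective, with kernel $N_{h-1}(\min\pi')$. If $\pi'$ has one part, the component is zero. Its source is then $\bbK$ for $h=0$, and $0$ for $h>0$.

Since $Q\to A$ is surjective, the homology of $\Kos_h(R)$ is the homology of its kernel. For $h=0$, the kernel is one-dimensional and lies in degree $2$. For $h>0$, it is a complex of the form $\Kos_{h-1}(R')$ shifted by one, because pull-backs commute with residues. So the first two statements follow by induction.

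For \eqref{kos} with $h=0$, the subcomplex $A$ also has a summand for the partition $\pi'$ with one part. The corresponding component of $Q\to A$ is the isomorphism $\pm\rho_{mj}$ from the triangle to the edge. So $Q\to A$ is bijective.
\end{proof}

\begin{claim}[cf.\ \cite{Jon}]\label{cl:PI}
Let $M$ be a matroid of rank $\varrho$, and let $\Sigma$ be a simplicial complex on its ground set, with $\emptyset\in\Sigma$. Suppose that $\tau\cup e\in\Sigma$ whenever $\tau\in\Sigma$ and $e$ is not in the closure of $\tau$. Then the augmented chain complex of $\Sigma$, graded by cardinality, has no homology below degree $\varrho$.
\end{claim}
\begin{proof}
We use induction on the size of the ground set. We may assume that $\varrho>0$, and we pick an element $e$ which is not a loop. If $e$ is a coloop, then $\Sigma$ is a cone. Otherwise, the faces which do not contain $e$ satisfy the hypothesis for $M\setminus e$, which has rank $\varrho$. The link of $e$ satisfies it for $M/e$, which has rank $\varrho-1$. The former span a subcomplex, and the quotient is the complex of the link shifted by one. The claim follows from the long exact sequence.
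\end{proof}

\section{Outerplanar graphs and wheels}\label{app:wheels}

In this appendix $\bbK$ has characteristic zero. Kontsevich's even graph complex $\mathsf{G}$ is spanned by the isomorphism classes of connected simple graphs with all valencies $\ge3$ and with ordered edges, where reordering acts by the sign. The differential contracts edges, and the terms which are not simple are discarded. We use two results.
\begin{itemize}
\item The projection of $\mathsf{G}$ onto its quotient $\mathsf{G}^{tri}$ by the graphs which are not $3$-connected is a quasi-isomorphism \cite{W3}.
\item The wheel $W_g$ with $g$ spokes is a cycle with non-zero homology class for every odd $g\ge3$ \cite{RW}, \cite{W}.
\end{itemize}
So Corollary \ref{cor:wheels} is a consequence of

\begin{prop}
The homology of the subcomplex of $\mathsf{G}^{tri}$ spanned by planar graphs has the basis $W_3,W_5,W_7,\dots$.
\end{prop}
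\begin{proof}
Fix the loop order $g\ge3$, and let $|S|=n=g+1$. Let $\sB'\subset\sB(S)$ be the subcomplex spanned by the graphs which are not $3$-connected. Planar duality preserves $3$-connectivity and exchanges contraction with deletion. So, by Whitney's theorem, the complex in question is $(\sB(S)/\sB')_{\bbS_n}$.

By \eqref{LH} and the Leray--Hirsch theorem, $H^\bullet(\cM_S)$ embeds, $\bbS_{n-1}$-equivariantly, into the cohomology of the space of configurations of $n-1$ points in $\mathbb{C}$. The latter does not contain the sign representation \cite{Leh}. Hence $\sB(S)_{\bbS_n}$ is acyclic, by Theorem \ref{thm:B}. It therefore suffices to compute the homology of $\sB'_{\bbS_n}$.

Let $\mathsf{O}\subset\sB'$ be the subcomplex of outerplanar graphs. By Claim \ref{cl:dichotomy}, the quotient $\sB'/\mathsf{O}$ is spanned by the graphs with $T'\ne\emptyset$. It is acyclic by Case 1 in the proof of Proposition \ref{prop:qiso}.

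The complex $\mathsf{O}$ is a direct sum over Hamiltonian cycles. Each summand is the shifted augmented chain complex of the complex of non-crossing diagonals of an $n$-gon, which is a sphere. So its homology is one-dimensional, and the generator is a signed sum of all triangulations. Since $\bbS_n$ permutes the summands transitively, the homology of $\mathsf{O}_{\bbS_n}$ has dimension at most one.

If $n$ is odd, consider the triangulation whose diagonals all meet at one vertex. The reflection which fixes this vertex acts on the edges as a product of $n-2$ transpositions. So it reverses the sign of the generator, and the coinvariants vanish. If $n$ is even, the planar cycle $W_g$ is non-zero in the homology of $\mathsf{G}^{tri}$. So it is non-zero in the homology of the planar subcomplex, and it spans this homology in loop order $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V.I. Arnold, The cohomology ring of the colored braid group, Math. Notes {\bf 5} (1969) 138--140.

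\bibitem{BBLSW} E. Babson, A. Bj\"orner, S. Linusson, J. Shareshian and V. Welker, Complexes of not $i$-connected graphs, Topology {\bf 38} (1999) 271--299; arXiv:math/9705219.

\bibitem{BEL} M.R. Best, P. van Emde Boas and H.W. Lenstra, A sharpened version of the Aanderaa--Rosenberg conjecture, Report ZW 30/74, Mathematisch Centrum, Amsterdam, 1974.

\bibitem{CGV} J. Conant, F. Gerlits and K. Vogtmann, Cut vertices in commutative graphs, Q. J. Math. {\bf 56} (2005) 321--336.

\bibitem{Cra} M. Crainic, On the perturbation lemma, and deformations, arXiv:math/0403266.

\bibitem{DR} V.A. Dolgushev and C.L. Rogers, The cohomology of the full directed graph complex, arXiv:1711.04701.

\bibitem{Get} E. Getzler, Operads and moduli spaces of genus $0$ Riemann surfaces, in {\it The moduli space of curves}, Progr. Math. {\bf 129}, Birkh\"auser, 1995, 199--230.

\bibitem{GN} O. Gim\'enez and M. Noy, Asymptotic enumeration and limit laws of planar graphs, J. Amer. Math. Soc. {\bf 22} (2009) 309--329.

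\bibitem{Har} J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, Invent. Math. {\bf 84} (1986) 157--176.

\bibitem{Jon3} J. Jonsson, On the topology of simplicial complexes related to $3$-connected and Hamiltonian graphs, J. Combin. Theory Ser. A {\bf 104} (2003) 169--199.

\bibitem{Jon} J. Jonsson, {\it Simplicial complexes of graphs}, Lecture Notes in Math. {\bf 1928}, Springer, 2008.

\bibitem{KSS} J. Kahn, M. Saks and D. Sturtevant, A topological approach to evasiveness, Combinatorica {\bf 4} (1984) 297--306.

\bibitem{Kon} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, Comm. Math. Phys. {\bf 147} (1992) 1--23.

\bibitem{Leh} G.I. Lehrer, On the Poincar\'e series associated with Coxeter group actions on complements of hyperplanes, J. London Math. Soc. (2) {\bf 36} (1987) 275--294.

\bibitem{LSW} S. Linusson, J. Shareshian and V. Welker, Complexes of graphs with bounded matching size, J. Algebraic Combin. {\bf 27} (2008) 331--349; arXiv:math/0410345.

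\bibitem{RW} C.A. Rossi and T. Willwacher, P. Etingof's conjecture about Drinfeld associators, arXiv:1404.2047.

\bibitem{Tur} V. Turchin, Homologies of complexes of doubly connected graphs, Russian Math. Surveys {\bf 52} (1997) 426--427.

\bibitem{Tut} W.T. Tutte, {\it Connectivity in graphs}, University of Toronto Press, 1966.

\bibitem{Vas} V.A. Vassiliev, Complexes of connected graphs, in {\it The Gel'fand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993, 223--235.

\bibitem{W} T. Willwacher, M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra, Invent. Math. {\bf 200} (2015) 671--760; arXiv:1009.1654.

\bibitem{W3} T. Willwacher, The triconnected Kontsevich graph complex, arXiv:2503.17131.

\end{thebibliography}
\end{document}
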